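\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\crit}{\mathrm{cr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

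\title{\bf The Critical Ising Model on Random Surfaces:\\ Limit of the Partition Function and Enumeration in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that at the Ising critical point the partition function of the quartic $2$-matrix model, divided by an explicit factor, converges to an entire $\boldsymbol\tau$-function of the $(3,4)$ string equation. The convergence is locally uniform in all three complex scaling parameters, zeros included. We determine the multiplicative constant and the optimal rate $n^{-2/7}$. This strengthens a theorem of Duits, Hayford and Lee, which treats the logarithmic differential at real, non-singular parameters. We also prove the conjectured asymptotics of the Ising model on $4$-regular maps of every genus, at every temperature and magnetic field, with explicit constants. The proofs rest on a direct study of the discrete string equations.
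\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the partition function
\begin{equation}
Z_n(\tau,t,H;N):=\iint\exp N\tr\Big[\tau\mathsf{XY}-\tfrac12\mathsf X^2-\tfrac12\mathsf Y^2-\tfrac t4\big(e^{H}\mathsf X^4+e^{-H}\mathsf Y^4\big)\Big]\,d\mathsf X\,d\mathsf Y
\end{equation}
of two $n\times n$ Hermitian matrices. The integral converges for $t>0$, and we reach $t<0$ by continuation through the upper half-plane. By Wick's theorem, as formal series in $t$,
\begin{equation}\label{wick}
\log\frac{Z_n(\tau,t,H;N)}{Z_n(\tau,0,0;N)}=\sum_{g\ge0}n^{2-2g}F_g\Big(\tau,\frac{tn}{N},H\Big),\qquad
F_g(\tau,t,H)=\sum_{j\ge1}\frac{\mathcal Z_{j,g}(\tau,H)}{j!}\Big(\frac{-t\tau}{4(1-\tau^2)^2}\Big)^j .
\end{equation}
Here $\mathcal Z_{j,g}$ is the Ising partition function at inverse temperature $-\frac12\log\tau$ and field $H$, summed over connected labeled $4$-regular maps with $j$ vertices and genus $g$.

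Kazakov and Boulatov \cite{Kaz,BK} solved the planar problem and found a third order transition at $(\tau,t,H)=(\frac14,-\frac5{72},0)$. Formal expansions \cite{BDKS,CGM,GM} then predicted that near this point $Z_n$ becomes a $\boldsymbol\tau$-function of the $(3,4)$ string equation. The analogous Painlev\'e~I limit of the $1$-matrix model was established by Riemann--Hilbert methods \cite{FIK,DK,BD}. For the $2$-matrix model this step was taken by Duits, Hayford and Lee. They computed $F_0$ in \cite{DHL1}. In \cite[Theorem 1.1]{DHL2} they proved that the regularized differential of $\log Z_n$ converges to the $\boldsymbol\tau$-differential, for real scaling parameters outside a singular set. A differential determines $Z_n$ only up to a factor depending on $n$, and it is singular at the zeros of $\boldsymbol\tau$. Our first theorem removes both limitations.

On the combinatorial side, the planar exponents are known for triangulations \cite{BBM,AMS,CT}, and for $4$-regular maps in a weak field \cite{Tok}. In higher genus there is an efficient recursion for cubic maps \cite{BCL}, and topological recursion describes the singular limits of the $F_g$ \cite{EO}. For maps without spins the asymptotics are known in every genus \cite{BGR,BGM,BGH}. The asymptotics of $\mathcal Z_{j,g}$ predicted in \cite{DGZ} are stated as an open conjecture in \cite{DHL2}. Our second theorem proves that conjecture.

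\subsection{The $(3,4)$ string equation and a special tau-function}

We start from the string equation of \cite{H1,DHL2}, whose unknowns $U,V$ depend on $(\eta,\mu,\nu)$, and put $u=U-\frac53\eta$ and $x=\frac{125}{108}\eta^3-\nu$. With $'=\partial_x$ the equation becomes
\begin{equation}\label{string}
\mathsf P(u,V):=\tfrac1{12}u''''-\tfrac34uu''-\tfrac38u'^2+\tfrac12u^3+\tfrac56\eta\big(\tfrac32u^2-u''\big)+\tfrac32V^2=x,\qquad 3uV-V''=2\mu .
\end{equation}
Replace $\partial_x$ by $\lambda\partial_x$. For large $x$ there is then a unique formal solution $\sum_g\lambda^{2g}(u_g,V_g)$ with $u_0\sim(2x)^{1/3}$. Its leading term solves $\mathcal X(u_0)=x$, where $\mathcal X(v):=\frac12v^3+\frac54\eta v^2+\frac23\mu^2v^{-2}$. Set
\begin{equation}
\varpi_0:=-\frac12\int^{u_0}(\mathcal X(v)-x)^2\,dv,\qquad \varpi_1:=-\frac1{12}\log\Big(\frac13u_0\mathcal X'(u_0)\Big).
\end{equation}
The primitive is the Laurent polynomial in $v$ without constant term.

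\begin{prop}\label{special}
Let $\delta>0$ and let $(\eta,\mu)$ range over a bounded set. For $R$ large, \eqref{string} has exactly one solution with $(u,V)\sim\sum_g(u_g,V_g)$ in the sector
\[
|x|>R,\qquad -\tfrac{3\pi}7+\delta<\arg x<\tfrac{9\pi}7-\delta .
\]
It is holomorphic in $(\eta,\mu,x)$. In this sector there is a unique function $\log\cT$ such that
\[
\partial_x^2\log\cT=-u,\qquad \log\cT=\varpi_0+\varpi_1+O(x^{-7/3}).
\]
\end{prop}

The proof is in Appendix \ref{app:special}. We quote two facts about \eqref{string}.
\begin{itemize}
\item[(Q1)] \emph{Painlev\'e property} \cite{H1,H2}. For fixed $(\eta,\mu)$, every local holomorphic solution extends meromorphically to the $x$-plane. This is a consequence of the isomonodromic representation in \cite{H1}: the variable $x$ enters the Riemann--Hilbert problem only through a subdominant exponent, so the analytic Fredholm theorem applies on all of $\CC$. See \cite{Miwa} for the general theorem and \cite{BS} for string equations.
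\item[(Q2)] \emph{Hamiltonian form} \cite[Theorem 1.1]{H1}. There are polynomial Hamiltonians $H_1,H_2,H_5$ that generate compatible flows in $\nu,\mu,\eta$, the first of which is the string equation. On common solutions the form $\omega:=H_1d\nu+H_2d\mu+H_5d\eta$ is closed, and $\partial_\nu H_1=-U$.
\end{itemize}
We use (Q1) once, in the proof of Theorem \ref{main}, and (Q2) only for Corollary \ref{cor}.

\subsection{Main results}

\begin{defn}\label{scaling}
For $(\eta,\mu,\nu)\in\CC^3$ put $x=\frac{125}{108}\eta^3-\nu$, $\fn=4n/5$, and
\[
\tau=\tfrac14-\tfrac5{12}\eta\,\fn^{-2/7},\qquad H=\tfrac23\mu\,\fn^{-5/7},\qquad t=-\tfrac1{12}+\tfrac29\tau^2+\tfrac1{18}x\,\fn^{-6/7}.
\]
\end{defn}

This is the scaling of \cite[Definition 1.1]{DHL2} with $\kappa=1$.\footnote{The constants printed there correspond to $\fn=16n/5$. The value $4n/5$ is the one that agrees with \cite[Theorem 1.2]{DHL2}.} Other values of $\kappa$ move $(\eta,\mu,\nu)$ by $O(n^{-2/7})$, so they are covered as well. In the rest of this subsection
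\begin{equation}\label{dictionary}
c=\cosh\tfrac H2,\qquad h=\sinh\tfrac H2,\qquad s=-3t .
\end{equation}
Throughout the paper $d:=c^2-h^2-\tau^2$. The regular part of the free energy is
\begin{equation}\label{Freg}
\begin{gathered}
F_{reg}:=\frac12\log\frac ds+\frac34-\frac{I_1}s+\frac{I_2}{2s^2},\qquad I_1=\tfrac12c^2+h^2-\tfrac89\tau^2,\\
I_2=\tfrac1{12}c^4+\tfrac34c^2h^2+\tfrac16h^4-\tfrac13c^2\tau^2-3h^2\tau^2+\tfrac{19}{54}\tau^4 .
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
The function $\cT$ extends to an entire function on $\CC^3$. With $\tau,t,H$ as in Definition \ref{scaling}, as $n\to\infty$,
\[
\frac{Z_n(\tau,t,H;n)}{Z_n(\tau,0,0;n)}=\Big(\frac5{24}\Big)^{1/12}\Big(\frac{4n}5\Big)^{1/14}e^{n^2F_{reg}}\Big[\cT(\eta,\mu,x)+O(n^{-2/7})\Big],
\]
uniformly on compact subsets of $\CC^3$. The exponent $2/7$ cannot be increased.
\end{theorem}

By Hurwitz's theorem, the zeros of $Z_n$ in the critical window converge to those of $\cT$. Differentiation gives the following.

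\begin{cor}\label{cor}
There is a polynomial $\Pi(\eta,\mu,\nu)$ such that $\boldsymbol\tau:=e^{\Pi}\cT$ satisfies $\mathbf d\log\boldsymbol\tau=\omega$. Put $Z_{reg}:=Z_n(\tau,0,0;n)e^{n^2F_{reg}-\Pi}$. Then, locally uniformly on $\{\cT\ne0\}\subset\CC^3$,
\[
\mathbf d\log\frac{Z_n(\tau,t,H;n)}{Z_{reg}}=H_1d\nu+H_2d\mu+H_5d\eta+O(n^{-2/7}).
\]
\end{cor}

For real parameters, and up to the choice of regularization, this is the convergence proved in \cite{DHL2}. Comparing the two identifies our solution of \eqref{string} with the one defined there by Stokes data. We do not use this identification. We also do not decide whether $\cT$ has real zeros; Theorem \ref{main} holds either way.

The second theorem involves the planar curve of \cite{BK,DHL1},
\begin{equation}
\Sigma(z):=\frac{c^2z}{(1+z)^2}-\frac{h^2z}{(1-z)^2}-\tau^2z+\frac{\tau^2}3z^3 .
\end{equation}
Let $z_\crit$ be the smallest positive zero of $\Sigma'$, and put $s_\crit=\Sigma(z_\crit)$ and $r_\crit=\tau s_\crit/(12(1-\tau^2)^2)$. Define rational numbers $y_g,v_g$, with $y_0=v_0=1$, through the formal solutions
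\begin{align}
y&=\textstyle\sum_g y_g\,x^{(1-5g)/2}&&\text{of}& y^2-\tfrac13y''&=x,\label{PI}\\
v&=\textstyle\sum_g v_g\,x^{(1-7g)/3}&&\text{of}& v^3-\tfrac32vv''-\tfrac34v'^2+\tfrac16v''''&=x.\label{veq}
\end{align}
Up to scaling, these are Painlev\'e I and the case $\eta=\mu=0$ of \eqref{string}.

\begin{theorem}\label{maps}
Let $0<\tau<1$, $H\in\RR$ and $g\ge0$. As $j\to\infty$,
\[
\mathcal Z_{j,g}(\tau,H)=j!\,C_g\,r_\crit^{-j}\cdot
\begin{cases}
j^{(5g-7)/2}\,[1+O(j^{-1/2})],&(\tau,H)\ne(\frac14,0),\\
j^{(7g-10)/3}\,[1+O(j^{-1/3})],&(\tau,H)=(\frac14,0).
\end{cases}
\]
The constants are strictly positive, and are given in the two cases by
\[
C_g=-\frac{\ell^{g}K^{(1-g)/2}\,y_g}{\Gamma\big(\frac{5g-1}2\big)}\qquad\text{and}\qquad C_g=-\frac{(5/2)^{(1-g)/3}\,v_g}{\Gamma\big(\frac{7g-1}3\big)} .
\]
Here $K=2s_\crit/(z_\crit^2|\Sigma''(z_\crit)|)$. We have $\ell=2$ on the coexistence line $H=0$, $\tau<\frac14$, and $\ell=1$ elsewhere.
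\end{theorem}

\subsection{Biorthogonal polynomials and lattice equations}

Let $\tau,c,h$ be independent complex parameters, and let $\hbar$ lie on the Riemann surface of the logarithm. Put
\[
\phi=\tau\sx\sy-\frac{c-h}2\sx^2-\frac{c+h}2\sy^2+\frac\hbar{12}(\sx^4+\sy^4),\qquad \langle f,g\rangle=\iint f(\sx)g(\sy)e^{\phi}\,d\sx\,d\sy,
\]
where both contours are $(-\hbar)^{-1/4}\RR$. The determinant $D_k:=\det\langle\sx^i,\sy^j\rangle_{0\le i,j<k}$ is holomorphic in all parameters. Its Gaussian value, at $\hbar=0$, is a constant times $\tau^{k(k-1)/2}d^{-k^2/2}$. Let $\sZ_k$ be $D_k$ divided by this value. If $c,h$ are as in \eqref{dictionary} and $\hbar=-3t/N$, then $\sZ_k=Z_k(\tau,t,H;N)/Z_k(\tau,0,0;N)$ by \cite{Meh} and a rescaling.

Let $p_k,\tilde p_k$ be the monic biorthogonal polynomials, and put $\fh_k=\langle p_k,\tilde p_k\rangle$ and $f_k=\fh_k/\fh_{k-1}$. They satisfy $\sx p_k=p_{k+1}+R_kp_{k-1}+S_kp_{k-3}$, and likewise with tildes. We write
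\[
(Tw)_k=w_{k+1},\quad w^\pm=T^{\pm1}w,\quad \nabla=T-1,\quad M=\tfrac13(T^{-1}+1+T),\quad \Delta=M-1 .
\]
Integration by parts gives the discrete string equations \cite{Meh,Kaz,BK}:
\begin{gather*}
\tau S_k=\tau\tilde S_k=-\tfrac\hbar3f_kf_{k-1}f_{k-2},\qquad \tau R=f\,(c+h-\hbar M\tilde R),\qquad \tau\tilde R=f\,(c-h-\hbar MR),\\
k=-\tau f_k+R_k(c-h-\hbar MR)_k-\tfrac\hbar3(S_k+S_{k+1}+S_{k+2}).
\end{gather*}
Put $a=\frac\hbar2(R+\tilde R)$, $b=\frac\hbar2(R-\tilde R)$, $z=\hbar f/\tau$ and $s_k=k\hbar$, and extend all four sequences by zero for $k\le0$. The equations become the \emph{lattice equations}
\begin{equation}\label{lattice}
\begin{gathered}
z=\frac a{c-Ma},\qquad \cB:=b-z(h+Mb)=0,\\
\cE:=a(c-Ma)-b(h+Mb)-\tau^2z+\tfrac{\tau^2}3M(z^-zz^+)-s=0 .
\end{gathered}
\end{equation}
We regard $(a,b)$ as the unknowns. On solutions,
\begin{equation}\label{N}
s=z\mathcal N,\qquad \mathcal N:=(c-Ma)^2-(h+Mb)^2-\tau^2+\tfrac{\tau^2}9\big(z^{--}z^-+z^-z^++z^+z^{++}\big).
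\end{equation}
The partition function is recovered from
\begin{equation}\label{toda}
\sZ_0=1,\qquad \sZ_{k+1}\sZ_{k-1}\sZ_k^{-2}=d\,z_k/s_k\quad(k\ge1).
\end{equation}
The substitution $(\tau,c,h,\hbar)\mapsto(r\tau,rc,rh,r^2\hbar)$ fixes $\sZ_k$ and $z$, and multiplies $a,b$ by $r$. So we may normalize $c=1$.

\subsection{Strategy of the proof and notation}

The proof of Theorem \ref{main} has two parts. When $\im x$ is large, the ray $s_k=k\hbar$ stays far enough from the critical point for \eqref{lattice} to be solved by a contraction on all of $\mathbb Z$. Summing \eqref{toda} from $k=1$ then gives $Z_n$ together with its constant. To reach all other $x$, we deform the parameters and view \eqref{lattice} as an eight-dimensional ODE. Six of its modes converge to \eqref{string}. The other two are fast, and we choose the direction of deformation so that their large exponents cancel.

Section \ref{sec:calc} reduces Theorem \ref{main} to two propositions. Sections \ref{sec:alg} and \ref{sec:planar} contain algebraic preparations, and Sections \ref{sec:stab} and \ref{sec:cont} prove the propositions. Theorem \ref{maps} is proved in Section \ref{sec:maps}. The formal expansions that we use follow \cite{BIZ,BDKS,CGM,GM}.

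The letters $C$ and $c_0$ denote large and small positive constants, and $A\asymp B$ means $c_0B\le A\le CB$. Near the critical point we use
\[
\theta=16\tau^2-1,\qquad s_*=s_*(\tau)=\tfrac14-\tfrac23\tau^2,\qquad X=6(s_*-s),\qquad s_c=s_*(\tfrac14)=\tfrac5{24}.
\]

\section{Calculation of the critical partition function}\label{sec:calc}

\subsection{Proof of Theorem \ref{main}}

For $s=n\hbar$ define
\[
\cT_n:=(24/5)^{1/12}\,\fn^{-1/14}\,e^{-n^2F_{reg}}\,\sZ_n .
\]
This is invariant under the homogeneity above. Normalize $c=1$ and define \emph{adapted coordinates} $(\eta,\mu,x)$ by
\begin{equation}\label{adapted}
\eps=(6\hbar)^{1/7},\qquad \theta=-\tfrac{10}3\eta\eps^2,\qquad h=\tfrac13\mu\eps^5,\qquad 6(s_*-n\hbar)=x\eps^6 .
\end{equation}
Then $n\eps^7=\frac54+\frac56\eta\eps^2-x\eps^6$. On compact sets this determines $\eps=\fn^{-1/7}(1+O(\eps^2))$ holomorphically. The adapted coordinates differ from those of Definition \ref{scaling} by $O(\eps^2)$, so it suffices to prove the theorem in adapted coordinates. We use them from now on.

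Assign \emph{weights} as follows:
\begin{equation}\label{weights}
\nabla^j(a-\tfrac12):\ \min(2+j,6),\qquad \nabla^jb:\ 3+j,\qquad \theta:\ 2,\qquad h:\ 5,\qquad X,\ c-1:\ 6,\qquad \hbar:\ 7 .
\end{equation}
The \emph{state variables} are $\nabla^j(a-\frac12)_n$ for $0\le j\le5$ and $\nabla^jb_n$ for $j=0,1$. Let $W\in\CC^8$ be the vector of state variables, each divided by $\eps^{\text{weight}}$. Let $\widetilde W$ be the same vector formed from the sequences
\[
\tilde a_{n+j}=\tfrac12-\tfrac14\eps^2u(x-j\eps),\qquad \tilde b_{n+j}=\tfrac12\eps^3V(x-j\eps).
\]

\begin{prop}\label{propA}
Let $(\eta,\mu)$ range over a bounded set. There is $R$ such that, locally uniformly in $\mathcal S:=\{|x|>R,\ |\arg x-\frac\pi2|<\frac\pi4\}$,
\[
\log\cT_n=\log\cT+O(\eps^2),\qquad W=\widetilde W+O(\eps^2).
\]
If $\eta=\mu=0$ and $|x|$ is large, the first error is not $o(\eps^2)$.
\end{prop}

\begin{prop}\label{propB}
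Let $\Gamma$ be a compact path starting in $\mathcal S$, along which $(u,V)(\eta_0,\mu_0,\cdot)$ continues holomorphically. Continue $\log\cT$ along $\Gamma$. Then $\log\cT_n=\log\cT+O(\eps^2)$, uniformly for $x$ on $\Gamma$ and $(\eta,\mu)$ near $(\eta_0,\mu_0)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $(\eta_0,\mu_0)$. By (Q1) there are arbitrarily large circles $|x|=R'$ on which the meromorphic continuation of $(u,V)$ has no pole. Apply Proposition \ref{propB} to such a circle, starting at $iR'$. It gives $\cT_n-\cT_{n'}=O(n^{-2/7})$ on the circle, uniformly for $n'\ge n$ and $(\eta,\mu)$ near $(\eta_0,\mu_0)$.

For large $n$ the functions $\cT_n$ are holomorphic in the disc. By the maximum principle the same bound holds there. So $\cT_n$ converges at rate $n^{-2/7}$, locally uniformly on $\CC^3$, to an entire function. This function equals $\cT$ in $\mathcal S$.

Optimality follows from the last assertion of Proposition \ref{propA}, because for $\eta=\mu=0$ the two systems of coordinates differ only by $O(\eps^6)$.
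\end{proof}

\subsection{Proof of Corollary \ref{cor}}

Let $Y$ be the vector of Darboux coordinates of our solution. Since the flows in (Q2) are compatible, the difference between $\partial_\mu Y$ and the Hamiltonian vector field of $H_2$ at $Y$ solves the linearized string equation. It grows at most polynomially in the sector of Proposition \ref{special}, so it vanishes by Appendix \ref{app:special}. The same holds for $\eta$ and $H_5$.

Hence $\omega-\mathbf d\log\cT=\mathbf d\Pi$ for some $\Pi$, and $\partial_\nu^2\Pi=-U+u=-\frac53\eta$. So $\Pi$ is a polynomial in $\nu$. Both forms have expansions in powers of $x^{-1/6}$ whose coefficients are polynomials in $(\eta,\mu)$. Therefore $\Pi$ is a polynomial. The convergence follows from Theorem \ref{main} and Cauchy's estimates.\qed

\section{Lattice equations: algebraic results}\label{sec:alg}

\begin{lemma}\label{lin}
Let $c=1$ and $h=0$. At the constant sequence $a=\zeta/(1+\zeta)$, $b=0$, the linearization of $(\cE,\cB)$ is $\big(L_\zeta\,\delta a/(1+\zeta),\ (1-\zeta M)\delta b\big)$, where
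\[
L_\zeta=(1-\zeta M)(1-Q_\zeta^2),\qquad Q_\zeta=\tau(1+\zeta)(1+\zeta M).
\]
At the \emph{critical constant} $\zeta=1$, $\tau=\frac14$, this gives $\delta\cE=\frac18\Delta^2(M+3)\delta a$.
\end{lemma}

\begin{proof}
We have $\delta z=(1+\zeta)(1+\zeta M)\delta a$ and $\delta\cE=(1+\zeta)^{-1}(1-\zeta M)\delta a-\tau^2(1-\zeta^2M^2)\delta z$. The terms coupling $\delta a$ and $\delta b$ vanish at $b=h=0$.
\end{proof}

\begin{lemma}\label{crit}
Let $\hat u,\hat V$ be bounded and holomorphic in the unit disc. Put $c=1$ and
\begin{gather*}
a_{k+j}=\tfrac12-\tfrac14\rho^2\hat u(j\rho),\qquad b_{k+j}=\tfrac12\rho^3\hat V(j\rho),\\
\theta=-\tfrac{10}3\eta\rho^2,\qquad h=\tfrac13\mu\rho^5,\qquad 6(s_*-s_k)=x\rho^6 .
\end{gather*}
Then $6\rho^{-6}\cE_k$ and $6\rho^{-5}\cB_k$ are holomorphic in $\rho^2$ near $0$, uniformly for bounded data. At $\rho=0$ they equal $x-\mathsf P(\hat u,\hat V)$ and $3\hat u\hat V-\hat V''-2\mu$, evaluated at the origin.

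Moreover, at the critical constant all monomials in the Taylor series of $\cE_k$ have weight at least $6$, and all those of $\cB_k$ have weight at least $5$.
\end{lemma}

\begin{proof}
Let $p=\frac12-a$ and $q=1-z$, and write a dot for $\partial_j$. The relation $a=z(1-Ma)$ reads $2p+\Delta p=q(\frac12+p+\Delta p)$. Hence $p=\frac14q+\frac18(q^2-\Delta q)+O(\rho^6)$. Modulo $\rho^8$,
\begin{align*}
16\,a(1-Ma)&=4-q^2+2\Delta q-q^3+\Delta(q^2)-\Delta^2q,\\
\tfrac13M(z^-zz^+)-z&=-\tfrac23+q^2-2\Delta q-\tfrac13q^3+\Delta(q^2)-\Delta^2q+2q\Delta q-\tfrac13\dot q^2 .
\end{align*}
Multiply the second line by $16\tau^2=1+\theta$ and add. The terms of order $\rho^4$ cancel. Using $\Delta=\frac13\partial_j^2+O(\partial_j^4)$ in the remaining terms, we get
\[
6\cE=X-\Big[\tfrac1{12}\partial_j^4q-\tfrac34q\ddot q-\tfrac38\dot q^2+\tfrac12q^3-\tfrac\theta4\big(\tfrac32q^2-\ddot q\big)+6b^2\Big]+O(\rho^8).
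\]
Similarly $\cB=qb-\frac13\ddot b-h+O(\rho^7)$. As $q=\rho^2\hat u+O(\rho^4)$, this gives the values at $\rho=0$. Evenness in $\rho$ follows from the symmetries $j\mapsto-j$ and $(b,h)\mapsto(-b,-h)$.

Taking $\hat u,\hat V$ to be polynomials proves the last claim when $c=1$ and $\nabla^j(a-\frac12)$ has weight $2+j$. A monomial containing $c-1$, $\nabla^5a$ or $\nabla^6a$ has weight at least $6$ in any case.
\end{proof}

\begin{lemma}\label{flows}
For $\bullet\in\{c,\tau\}$ we have $\hbar\partial_\bullet a=\nabla G^\bullet$ and $\hbar\partial_\bullet b=\nabla J^\bullet$, where
\begin{align*}
G^c_k&=-\tfrac12\Big[a_ka_{k-1}+b_kb_{k-1}+\tau^2z_kz_{k-1}\big(1-\tfrac13z_{k+1}-\tfrac13z_{k-2}\big)\Big],& J^c_k&=-\tfrac12(a_kb_{k-1}+b_ka_{k-1}),\\
G^\tau_k&=\tau z_kz_{k-1}\Big[c-\tfrac13\textstyle\sum_{j=k-2}^{k+1}a_j\Big],& J^\tau_k&=\tau z_kz_{k-1}\Big[h+\tfrac13\textstyle\sum_{j=k-2}^{k+1}b_j\Big].
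\end{align*}
Furthermore,
\begin{equation}\label{second}
\hbar^2\partial_c^2\log\cT_n=-G^c_n-G^c_{n+1}+s_n-\tfrac12c^2-\tfrac34h^2+\tfrac13\tau^2 .
\end{equation}
At the critical constant, with $E=1+T^{-1}$ and the parameters held fixed,
\begin{equation}\label{cancel}
\delta G^c=-\tfrac1{16}(5-M^2)E\,\delta a,\qquad \delta(2G^c-G^\tau)=\tfrac1{24}(3M-7)(M+3)E\,\delta a .
\end{equation}
\end{lemma}

\begin{proof}
Write $p_k=\sx^k-\chi_k\sx^{k-2}+\cdots$, so that $R=\nabla\chi$. Vary $\phi$ by $\dot\phi$ and differentiate $\langle p_k,\tilde p_{k-2}\rangle=0$. This gives $\dot\chi_k=\langle\dot\phi\,p_k,\tilde p_{k-2}\rangle/\fh_{k-2}$. For $\dot\phi=\sx^2$, $\sy^2$ and $\sx\sy$ the recurrences yield, respectively,
\[
R_kR_{k-1}+S_k+S_{k+1},\qquad f_kf_{k-1},\qquad R_kf_{k-1}+S_k\tilde R_{k-2}/f_{k-2}.
\]
Insert the discrete string equations, and take the half-sum and half-difference with the tilded identities. This gives the flows.

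Next, $\partial_c\log\fh_k=-(a_k+a_{k+1})/\hbar$. Differentiate again and sum over $k<n$. Since $G^c_0=G^c_1=0$, we obtain $\hbar^2\partial_c^2\log D_n=-G^c_n-G^c_{n+1}$. The terms $\log d$ in $\log\cT_n$ cancel, and \eqref{second} follows from \eqref{Freg}.

Finally, $\delta z=2(1+M)\delta a$ and $T+T^{-2}=(3M-2)E$. These give the formula for $\delta G^c$, and $\delta G^\tau=\frac1{12}(3-M)E\,\delta a$.
\end{proof}

The factor $M+3$ in Lemma \ref{lin} produces the two fast modes. Its reappearance in \eqref{cancel} is the cancellation used in Section \ref{sec:cont}.

\section{The planar curve and the genus expansion}\label{sec:planar}

Constant solutions of \eqref{lattice} are given by $a=cz/(1+z)$, $b=hz/(1-z)$ and $s=\Sigma(z)$.

\begin{lemma}\label{curve}
Let $c>0$, $h\in\RR$, $\tau\ge0$ and $d>0$. Then $z_\crit\le1$, with equality exactly when $h=0$ and $\tau\le c/4$. It is a simple zero of $\Sigma'$ unless $h=0$ and $\tau=c/4$. The inverse branch $z(s)$ of $\Sigma$ with $z(0)=0$ is holomorphic in $\CC\setminus[s_\crit,\infty)$. It takes values in the open unit disc, and tends to $z_\crit$ as $s\to s_\crit$.
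\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Sigmaprime}
\Sigma'(z)=(1-z^2)\Big[\frac{c^2}{(1+z)^4}-\frac{h^2}{(1-z)^4}-\tau^2\Big].
\end{equation}
The bracket has negative derivative on $(-1,1)$ and equals $d$ at $0$. This proves the claims about $z_\crit$. It also shows that $\Sigma$ maps $(-1,z_\crit)$ increasingly onto $(-\infty,s_\crit)$.

Let $\mathbb D_+$ be the upper half of the unit disc, and $\mathbb H$ the upper half-plane. Since $\im\Sigma(e^{i\vartheta})=-\frac43\tau^2\sin^3\vartheta$, no point of $\partial\mathbb D_+$ is mapped into $\mathbb H$. So $\Sigma:\mathbb D_+\cap\Sigma^{-1}(\mathbb H)\to\mathbb H$ is proper.

For large $R$, the solutions of $\Sigma=iR$ in the closed disc lie near the poles. They are approximately $-1\pm e^{i\pi/4}cR^{-1/2}$ and, if $h\ne0$, $1\pm e^{i\pi/4}|h|R^{-1/2}$. Exactly one of them lies in $\mathbb D_+$. The proper map therefore has degree one. Its inverse extends across $(-\infty,s_\crit)$ by reflection.
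\end{proof}

Let $\cF_g(s):=s^{2-2g}F_g$, so that \eqref{wick} reads $\log\sZ_k\sim\sum_g\hbar^{2g-2}\cF_g(k\hbar)$. The power of $s$ in $\cF_g$ counts faces. Hence $\cF_g(0)=0$ for all $g$, and $\cF_0=O(s^3)$.

\begin{lemma}\label{formal}
With $T=e^{\hbar\partial_s}$, the equations \eqref{lattice} have a unique formal solution $(\mathbf a,\mathbf b,\mathbf z)=\sum_g\hbar^{2g}(a^{(g)},b^{(g)},z^{(g)})$ with $z^{(0)}=z(s)$. Its coefficients are rational functions of $z(s)$, with poles only at $\pm1$ and at the zeros of $\Sigma'$. They vanish at $s=0$, and
\begin{equation}\label{formaltoda}
\log\frac{d\,\mathbf z}s=(T-2+T^{-1})\sum_g\hbar^{2g-2}\cF_g .
\end{equation}
In particular, with $z=z(s)$,
\begin{equation}\label{F01}
\cF_0=\frac{s^2}2\log\frac{d\,z}s+\frac34s^2-\int_0^z\Big(s\Sigma(w)-\frac12\Sigma(w)^2\Big)\frac{dw}w,\qquad
\cF_1=-\frac1{12}\log\frac{z(1-z^2)\Sigma'(z)}s .
\end{equation}
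\end{lemma}

The formula for $\cF_0$ is that of \cite{BK,DHL1}. For genus one in general $2$-matrix models see \cite{EKK}.

\begin{proof}
The first two equations of \eqref{lattice} express $\mathbf a,\mathbf b$, order by order, as differential polynomials in $\mathbf z$. Their coefficients have poles only at $-1$ and $1$ respectively, and $\mathbf b=0$ if $h=0$.

Write $a,b$ for the leading terms, and let primes on $a,b,z$ mean $\partial_s$. At order $\hbar^2$, the terms $a(c-Ma)$, $-b(h+Mb)$ and $\frac{\tau^2}3M(z^-zz^+)$ contribute $-\frac z{3z'}$ times $(a'^2)'$, $(b'^2)'$ and $-\tau^2(zz'^2)'$ respectively. So $\cE=0$ becomes
\begin{equation}\label{scalar}
s=\Sigma(\mathbf z)-\frac{\hbar^2\mathbf z}{3\mathbf z'}\big(\Xi(\mathbf z)\,\mathbf z'^2\big)'+O(\hbar^4),\qquad \Xi(z):=\frac{c^2}{(1+z)^4}+\frac{h^2}{(1-z)^4}-\tau^2z .
\end{equation}
Each term of order $\hbar^{2j}$ contains $2j$ derivatives. This equation determines the $z^{(g)}$ recursively. They vanish at $s=0$ by \eqref{N}.

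Now evaluate the formal solution at $s=k\hbar$ for $k\ge0$. This gives a solution of \eqref{lattice} in $\hbar\CC[[\hbar]]$, because the site $-1$ enters the equations at $k\ge1$ only through a product with $z_0=0$. Such a solution is unique, since to leading order the equations read $a=cz$, $b=hz$, $d\,z=s$. It is therefore the asymptotic expansion of the true coefficients as $\hbar\uparrow0$. By \eqref{toda}, the identity \eqref{formaltoda} holds at $s=k\hbar$ for every $k\ge1$, and hence identically.

At order zero, $\cF_0''=\log(d\,z/s)$, which integrates to the first formula. For the second, \eqref{Sigmaprime} gives
\begin{equation}\label{Xi}
\frac{d}{dz}\big[(1-z^2)\Sigma'\big]=-4(1-z^2)\,\Xi .
\end{equation}
Hence $z^{(1)}/z=\frac13(\Xi z'^2)'=-\frac1{12}\partial_s^2\log[(1-z^2)\Sigma']$. Since $\cF_1''=z^{(1)}/z-\frac1{12}\partial_s^2\log(z/s)$, the two sides of the second formula differ by an affine function. Both equal $(c^2+h^2)s/(6d^2)+O(s^2)$, the left side by Wick's theorem.
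\end{proof}

\begin{lemma}\label{scalform}
Put $c=1$, $\theta=-\frac{10}3\eta\rho^2$, $h=\frac13\mu\rho^5$, $X=x\rho^6$ and $6\hbar=\lambda\rho^7$. Then
\[
\mathbf a=\tfrac12-\tfrac14\rho^2\sum_g\lambda^{2g}u_g(x;\rho^2),\qquad \mathbf b=\tfrac12\rho^3\sum_g\lambda^{2g}V_g(x;\rho^2).
\]
Here $x^{(7g-1)/3}u_g$ and $x^{7g/3-1/2}V_g$ are convergent power series in $\rho^2x^{1/3}$, $\eta x^{-1/3}$ and $\mu x^{-5/6}$. At $\rho=0$, the functions $u_g,V_g$ form the formal solution of \eqref{string}.
\end{lemma}

\begin{proof}
Apply Lemma \ref{crit} with $\hat u(y)=u(x-\lambda y)$ and $\hat V(y)=V(x-\lambda y)$. The equations become power series in $\lambda^2$ whose coefficients are holomorphic in $\rho^2$. At $\lambda=\rho=\eta=\mu=0$ and $x=1$, the solution $(2^{1/3},0)$ has invertible Jacobian. The implicit function theorem and induction on $g$ give holomorphic $u_g,V_g$ near this point. Since $\mathbf a,\mathbf b$ do not depend on the choice of $\rho$, the stated homogeneity follows.
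\end{proof}

In adapted coordinates we have $6(s_*-\Sigma(1-\eps^2v))=\eps^6(\mathcal X(v)+O(\eps^2))$. Insert this into \eqref{F01} and into formula \eqref{Fsing} of Appendix \ref{app:reg}. At $s=n\hbar$ and for large $|x|$ we obtain
\begin{equation}\label{Flimit}
\hbar^{-2}\cF_0=n^2F_{reg}+\varpi_0+O(\eps^2),\qquad \cF_1=-\tfrac1{12}\log\big(\tfrac{24}5\eps^6\big)+\varpi_1+O(\eps^2).
\end{equation}
Letting $\eps\to0$ in \eqref{formaltoda} shows that $\varpi_g''=-u_g$ for $g=0,1$.

\section{Proof of Proposition \ref{propA}: stability analysis}\label{sec:stab}

In this section $c=1$.

\subsection{Reference sequences and norms}

A \emph{reference} is a pair $(\tau_0,\hbar_0)$ of one of two types:
\[
\text{(I)}\quad 0\le\tau_0\le\tfrac14,\ \ \hbar_0<0;\qquad\qquad \text{(II)}\quad \tau_0=\tfrac14,\ \ \im\hbar_0<0 .
\]
Let $\zeta(\sigma)$ be the branch of Lemma \ref{curve} for $\tau=\tau_0$ and $h=0$. On the ray $\sigma\in\hbar_0[0,\infty)$ put
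\[
\rho=\min\big(1,|\sigma-s_c|^{1/6}\big),\qquad \beta=(1+|\sigma|)^{1/2},\qquad \alpha=(1+\zeta)^{-1}.
\]
Let $\rho_*$ be the minimum of $\rho$ on the ray. A subscript $k$ means evaluation at $\sigma_k=\max(k,0)\hbar_0$. Uniformly over all references,
\begin{equation}\label{geometry}
|\zeta|\le1,\qquad 1-\re\zeta\asymp|1-\zeta|\asymp\rho^2,\qquad |\alpha|\asymp\beta,\qquad |\zeta'|\le C\rho^{-4}\beta^{-3}.
\end{equation}
Indeed, in the closed unit disc the only pole of $\Sigma$ is $-1$, where $\Sigma\sim-(1+z)^{-2}$, and its only critical point is $1$. Near $s_c$, which only type (II) approaches, $1-\zeta\sim(12(s_c-\sigma))^{1/3}$. This cube root has argument in $[0,\pi/3]$.

We use the reference for parameters $(\tau,h,\hbar)$ with $\hbar=\hbar_0s_*(\tau)/s_*(\tau_0)$. The small quantity is
\[
\gamma:=|\hbar_0|\rho_*^{-7}+|\tau-\tau_0|\rho_*^{-2}+|h|\rho_*^{-5}.
\]
Let $\Phi(w)=(\cE,\cB)$ for $w=(a,b)$, and let $w^0=(\alpha\zeta,0)$. Fix $q\in\{0,26\}$. We measure perturbations $v=(v^1,v^2)$ and residuals $r=(r^1,r^2)$ by
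\[
\|v\|_q=\sup_k\frac{\rho_k^q}{\beta_k}\bigg(\sum_{j=0}^4\frac{|\nabla^jv^1_k|}{\rho_k^{2+j}}+\sum_{j=0}^2\frac{|\nabla^jv^2_k|}{\rho_k^{3+j}}\bigg),\qquad
\|r\|_q=\sup_k\rho_k^q\bigg(\frac{|r^1_k|}{\beta_k^2\rho_k^6}+\frac{|r^2_k|}{\beta_k\rho_k^5}\bigg).
\]
These weights vary slowly. Both $\rho^6$ and $\beta^2$ are $1$-Lipschitz in $\sigma$, and $|\hbar_0|\le\gamma\rho_*^7$. So for $\gamma\le1$ and $m=1+\rho_k|k-l|$,
\begin{equation}\label{slow}
(\rho_k/\rho_l)^{\pm6}\le m,\qquad (\beta_k/\beta_l)^{\pm2}\le m,\qquad |\zeta_k-\zeta_l|\le C\gamma\rho_k^2m^2 .
\end{equation}
Define the frozen linearization, with $\tau=\tau_0$, by
\[
(\cL v)_k:=\big(\alpha_k(L_{\zeta_k}v^1)_k,\ ((1-\zeta_kM)v^2)_k\big).
\]

\subsection{Linear and nonlinear estimates}

\begin{lemma}\label{nonlinear}
If $\gamma$ and $\|w-w^0\|_0$ are sufficiently small, then $\Phi$ is holomorphic near $w$, and
\[
\|\Phi(w^0)\|_0\le C\gamma,\qquad \|(\Phi'(w)-\cL)v\|_q\le C\big(\gamma+\|w-w^0\|_0\big)\|v\|_q .
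\]
\end{lemma}

\begin{proof}
Fix $k$. The value $\Phi_k$ depends on the finitely many numbers $a_j-\alpha_k\zeta_k$ and $b_j$ with $|j-k|\le3$. Measure them by their differences, scaled as in $\|\cdot\|_0$. Add the variables $(\tau-\tau_0)/\rho_k^2$ and $h/\rho_k^5$.

In these variables, $(\cE_k/\beta_k^2\rho_k^6,\ \cB_k/\beta_k\rho_k^5)$ is holomorphic and bounded on a ball about the origin, with radius and bound independent of $k$ and of the reference. For small $\rho_k$ this follows from Lemma \ref{crit}, since $X=6(s_c-\sigma_k)s_*/s_c=O(\rho_k^6)$. Otherwise it follows from $|1-Ma|\asymp\beta_k$.

At the origin this function vanishes, and by Lemma \ref{lin} its derivative in $(a,b)$ is the $k$-th row of $\cL$. The sequence $w^0$ lies within $C\gamma$ of the origin. For $\rho_k\asymp1$ this follows from \eqref{geometry}. For small $\rho_k$ it follows from the Cauchy bounds $|\nabla^j(\alpha\zeta)_k|\le C|\hbar_0|^j\rho_k^{2-6j}$, $j\ge1$. Cauchy's estimates on the ball now give the lemma.
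\end{proof}

\begin{lemma}\label{linear}
For small $\gamma$, the operator $\cL$ is invertible and $\|v\|_q\le C\|\cL v\|_q$.
\end{lemma}

\begin{proof}
\emph{Constant coefficients.} Fix $k$ and drop the index. For $g=\sum_jg_jT^j$ put $\|g\|=\max_\pm\sum_j|g_j|e^{\pm\kappa\rho j}$, with $\kappa>0$ small and fixed. This norm is submultiplicative, and $\|T+T^{-1}\|\le2+2\kappa^2\rho^2$.

The diagonal coefficient of $1-\zeta M$ exceeds the norm of the remaining terms by at least $\frac13(1-\re\zeta)-\frac23\kappa^2\rho^2$. Moreover
\[
\|Q_\zeta\|^2\le\tfrac14|1+\zeta|^2(1+\kappa^2\rho^2)^2\le\big(1-\tfrac12(1-\re\zeta)\big)(1+\kappa^2\rho^2)^2 .
\]
By \eqref{geometry} and Neumann series, $g_1=(1-\zeta M)^{-1}$ and $g_2=(1-Q_\zeta^2)^{-1}$ have norm at most $C\rho^{-2}$.

For small $\rho$ we have $1-\zeta M=-\Delta+O(\rho^2)$ and $1-Q_\zeta^2=-\frac14(M+3)\Delta+O(\rho^2)$, and $M+3$ is invertible. Hence $\|\Delta g_i\|\le C$ in all cases. The identity
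\[
\nabla=\frac1J(T^J-1)-\frac1J\sum_{0\le l<i<J}T^l\nabla^2,\qquad J=\lceil1/\rho\rceil,
\]
then gives $\|\nabla g_i\|\le C\rho^{-1}$. Consequently $\|\nabla^jL_\zeta^{-1}\|\le C\rho^{j-4}$ for $j\le4$. For any sequence $v^1$ of polynomial growth,
\begin{equation}\label{green}
|\nabla^jv^1_k|\le C\rho_k^{j-4}\sup_l e^{-\kappa\rho_k|k-l|}\,|(L_{\zeta_k}v^1)_l|,\qquad 0\le j\le4 .
\end{equation}

\emph{Variable coefficients.} For $\tau_0=\frac14$, $L_\zeta$ is a polynomial in $1-\zeta$ and $\Delta$ with no terms of degree less than two. In type (I) we have $\rho\asymp1$. So in both types
\[
|((L_{\zeta_k}-L_{\zeta_l})v^1)_l|\le C|\zeta_k-\zeta_l|\max_{|i-l|\le3}\big((\rho_k^2+\rho_l^2)|v^1_i|+|\Delta v^1_i|\big).
\]
Together with \eqref{slow} this gives
\[
|(L_{\zeta_k}v^1)_l|\le Cm^C\beta_k\rho_k^{6-q}\big(\|\cL v\|_q+\gamma\|v\|_q\big).
\]
Insert this in \eqref{green}, and treat $v^2$ in the same way using $g_1$. We obtain $\|v\|_q\le C\|\cL v\|_q+C\gamma\|v\|_q$, and the last term can be absorbed.

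\emph{Surjectivity.} Rotate $\hbar_0$ through the lower half-plane to the negative axis, and then decrease $\tau_0$ to $0$. Along this path $\rho_*$ does not decrease, so the Banach spaces stay the same and the lower bound persists. By \eqref{geometry}, $\cL$ varies continuously in operator norm. At the end $L_\zeta=1-\zeta M$ with $-1<\zeta\le0$, which is strictly diagonally dominant and hence invertible. The method of continuity completes the proof.
\end{proof}

\subsection{Identification with the recurrence coefficients}

\begin{lemma}\label{ident}
Take a reference of type (II) with $\gamma$ small. Then $D_k\ne0$ for all $k$. The sequence $w=(a,b)$ formed from the biorthogonal polynomials satisfies
\[
\|w-w^*\|_q\le C\|\Phi(w^*)\|_q
\]
for every $w^*$ with $\|w^*-w^0\|_0\le\delta$. Here $\delta>0$ is an absolute constant.
\end{lemma}

\begin{proof}
By Lemmas \ref{nonlinear} and \ref{linear}, for either type of reference, $w\mapsto w-\cL^{-1}\Phi(w)$ maps the ball $\|w-w^0\|_0\le\delta$ to itself and contracts it in both norms. Its fixed point lies within $C\gamma$ of $w^0$ and satisfies the stated estimate. It remains to identify the fixed point.

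Move $(\tau,h)$ linearly to $(\frac14,0)$ with $\hbar_0$ fixed. Then rotate $\hbar_0$ to the negative axis. Finally decrease $\tau=\tau_0$ to a small positive value. Along this path $\gamma$ does not increase, and $w^0$ varies continuously in norm. With the reference frozen, $\Phi$ is holomorphic in $(\tau,h,\hbar)$ near each point of the path, because $|s_k|\le C\beta_k^2$. So the fixed points form an analytic continuation along the path. It therefore suffices to make the identification when $\tau>0$, $h\in\RR$ and $\hbar<0$ are all small. There we use positivity, in the spirit of \cite{LQ}.

For such parameters, $D_k$ is a positive multiple of a convergent matrix integral, so $z_k<0$ for $k\ge1$. Add a term $\xi\sx$ to $\phi$. Then $\partial_\xi\log D_k$ is minus the subleading coefficient of $p_k$. Differentiating $\langle p_k,\tilde p_{k-1}\rangle=0$ gives $\partial_\xi^2\log D_k|_{\xi=0}=R_k$. Thus $R_k$ is the variance of $\tr\mathsf X$, and is positive. So is $\tilde R_k$.

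Put $y=|\hbar|R$ and $\tilde y=|\hbar|\tilde R$. The lattice equations give
\[
y=|z|(1+h+M\tilde y),\qquad \tilde y=|z|(1-h+My).
\]
Multiplying these shows $|z|\le3$. The first also shows $|z|\le2y$. Hence $\cE=0$ yields
\[
y(1+My)=|s|\,(1+O(\kappa)),\qquad \kappa:=\tau^2+|h|+|\hbar| .
\]
The reference sequence $y^0=-\alpha\zeta$ satisfies the same relation, and $|\nabla y^0|\le C|\hbar|$. The ratios $r_k=y_k/y^0_k$, $k\ge1$, are therefore bounded, and
\[
r_k\big(p+p_-r_{k-1}+p_0r_k+p_+r_{k+1}\big)=1+O(\kappa).
\]
The four coefficients are nonnegative and sum to $1$, and $p_-+p_+\le\frac34$.

Let $\overline r=\max(1,\sup r_k)$ and $\underline r=\min(1,\inf r_k)$. Choosing $k$ near the extremes gives
\[
\overline r\big(\tfrac14+\tfrac34\underline r\big)\le1+C\kappa,\qquad \underline r\big(\tfrac14+\tfrac34\overline r\big)\ge1-C\kappa .
\]
Subtracting, $\overline r-\underline r\le8C\kappa$. The same holds for $\tilde y$. So $\|w-w^0\|_0\le C\kappa$, and $w$ is the fixed point.

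The identity $D_k=D_1^k\prod_{j=1}^{k-1}(\tau z_j/\hbar)^{k-j}$ now continues along the path, and $z_j\ne0$ by \eqref{N}. Finally, rotate both contours in $D_1$ to the angle $-\frac16\arg(-\hbar)$. For $0\le\arg(-\hbar)\le\frac{5\pi}4$, the quadratic and the quartic part of $\phi$ then both have negative real part. So the Wick expansion of $\sZ_1$ holds uniformly there, and $D_1\ne0$.
\end{proof}

\subsection{An approximate solution}

Let $x\in\mathcal S$ and let $n$ be large. Take $\tau_0=\frac14$ and $\hbar_0=\hbar s_c/s_*$. Then $\sigma_n=s_c-\frac{s_c}{6s_*}\eps^6x$. So the reference is of type (II), $\rho_*^6\asymp|\eps^6x|$, and $\gamma\le CR^{-1/3}$. We fix $R$ so large that Lemma \ref{ident} applies.

For $k\ge0$ put $x_k=x+(n-k)\eps$ and $X_k=\eps^6x_k=6(s_*-s_k)$. Since $\arg\eps\to0$, the points $x_k$ lie well inside the sector of Proposition \ref{special}. Moreover
\[
|x_k|\asymp|x|+|(n-k)\eps|,\qquad \rho_k^6\asymp\min(1,|X_k|).
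\]
Fix a small $X_0>0$, and define
\[
w^*_k=\big(a^{(0)}+\hbar^2a^{(1)},\ b^{(0)}+\hbar^2b^{(1)}\big)(s_k)+\mathbf 1_{|X_k|<X_0}\Big(-\tfrac14\eps^2(u-u_0-u_1),\ \tfrac12\eps^3(V-V_0-V_1)\Big)(x_k).
\]
For $k\le0$ this is zero.

\begin{lemma}\label{residual}
We have $\|w^*-w^0\|_0\le C\gamma$ and $\|\Phi(w^*)\|_{26}\le C|\hbar|^4$.
\end{lemma}

\begin{proof}
Suppose first that $|X_k|\ge X_0/2$. The second term of $w^*$ is $O(\hbar^4)$ near $k$. The functions $a^{(g)},b^{(g)}$ are holomorphic near the ray, uniformly in $(\tau,h)$ near $(\frac14,0)$. At infinity, $a^{(g)}/\sqrt{-s}$ and $b^{(g)}$ are holomorphic in $(-s)^{-1/2}$. Indeed, the equations for these unknowns are regular there, with invertible Jacobian. Both bounds follow from Taylor's theorem. The sites $k\le1$ are handled as in the proof of Lemma \ref{formal}.

Now let $|X_k|<X_0/2$. Apply Lemmas \ref{crit} and \ref{scalform} with $\rho=|X_k|^{1/6}$ and $\lambda=(\eps/\rho)^7$. The rescaled $\eta,\mu$ and $\lambda$ are $O(\gamma)$. Near $k$, the sequence $w^*$ corresponds to
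\[
\hat u(y)=(u_0+\lambda^2u_1)(\hat x-\lambda y;\rho^2)+\hat r(y),\qquad \hat x=X_k/\rho^6,
\]
and to a similar $\hat V$. By Proposition \ref{special}, $\hat r=O(\lambda^4)$ in the unit disc. This gives the first bound.

For the second, freeze $\hat x$, $\lambda$, the remainders and the rescaled parameters, and let $\rho$ vary. The scaled residual is holomorphic in $\rho^2$ in a fixed disc. It is $O(\lambda^4)$ there, because the truncated formal solution solves the equations to that order. It vanishes at $\rho=0$, because $(\hat u,\hat V)$ is then an exact, rescaled solution of \eqref{string}. By the Schwarz lemma it is $O(\rho^2\lambda^4)=O(\hbar^4\rho^{-26})$.
\end{proof}

Lemma \ref{ident} now gives
\begin{equation}\label{close}
\|w-w^*\|_{26}\le C|\hbar|^4 .
\end{equation}
For $x$ in a compact set and $k=n+O(1)$ we have $\rho_k\asymp|\eps|$, so $\hbar^4\rho_k^{-26}=O(\eps^2)$. Also $u_g(x;\eps^2)-u_g(x;0)=O(\eps^2)$, and likewise for $V_g$. Hence $W=\widetilde W+O(\eps^2)$.

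\subsection{Summation}

Put $\Omega=\log\cT-\varpi_0-\varpi_1$, so that $\Omega''=-(u-u_0-u_1)$. We claim that for $1\le k<n$,
\begin{equation}\label{logz}
\log\frac{d\,z_k}{s_k}=\Big[\log\frac{d\,z}s+\hbar^2\frac{z^{(1)}}z\Big](s_k)+\eps^2\Omega''(x_k)+O(\hbar^4\rho_k^{-24}).
\end{equation}
For $\rho_k\asymp1$ this follows from \eqref{close} and Taylor's theorem. Near $s=0$ we use $z/s=1/\mathcal N$ to avoid dividing by a small quantity. For small $\rho_k$ there are three contributions.
\begin{itemize}
\item By \eqref{close}, $a-a^*=O(\hbar^4\rho^{-24})$.
\item The second term of $a^*$ is $O(\hbar^4\rho^{-26})$, and its second difference is $O(\hbar^4\rho^{-24})$. Up to the allowed error, it changes $\log z$ by $4+O(\rho^2)$ times itself.
\item In the expansion of $\log z$ formed from the first term of $a^*$, the remainder of order $\hbar^4$ is controlled by $(a^{(1)})^2$, $\partial_s^2a^{(1)}$ and $\partial_s^4a^{(0)}$. These are $O(\rho^{-24})$ by Lemma \ref{scalform}.
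\end{itemize}

The right side of \eqref{logz} is also the second difference of $\hbar^{-2}\cF_0(s_k)+\cF_1(s_k)+\Omega(x_k)$. This follows from \eqref{formaltoda}, because $\partial_s^6\cF_0$ and $\partial_s^4\cF_1$ are $O(\rho^{-24})$ and $\Omega''''=O(x^{-4})$. By \eqref{toda}, the quantity
\[
E_k:=\log\sZ_k-\hbar^{-2}\cF_0(s_k)-\cF_1(s_k)-\Omega(x_k)
\]
therefore has second differences $O(\eps^4|x_k|^{-4})$.

Since $|x_0|\asymp|\eps|^{-6}$, we have $E_0=O(\hbar^2)$ and $\Omega(x_1)-\Omega(x_0)=O(\hbar^3)$. A map of genus at least two has at least three vertices, so the Wick expansion of $\sZ_1$ gives $E_1-E_0=O(\hbar^3)$. Summing twice,
\[
|E_n|\le C|\hbar|^2+C\sum_{j\ge1}\frac{j|\eps|^4}{(|x|+j|\eps|)^4}\le C\frac{|\eps|^2}{|x|^2}.
\]
With \eqref{Flimit} and $\eps=\fn^{-1/7}(1+O(\eps^2))$, this proves $\log\cT_n=\log\cT+O(\eps^2)$.

For the last assertion let $\eta=\mu=0$. Then $X=\frac12(1-z)^3+\frac9{32}(1-z)^4+\cdots$, and so
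\[
\log z=-(2X)^{1/3}-\tfrac5{16}(2X)^{2/3}+O(X).
\]
Integrating twice, the first error in \eqref{Flimit} equals $-\frac9{128}2^{2/3}x^{8/3}\eps^2+o(\eps^2)$. The second is $O(|x|^{1/3}\eps^2)$. The constants in this bound and in the bound for $E_n$ do not depend on $x$ once $n$ is large. So for large $|x|$ the term $x^{8/3}\eps^2$ cannot cancel.\qed

\section{Proof of Proposition \ref{propB}: continuation in the scaling variable}\label{sec:cont}

\subsection{The flow raises the weight}

Let $\cO$ be the ring of holomorphic germs at $0$ in the eight state variables and in $\theta,h,X,c-1,\hbar$, where $X=6(s_*-s_n)$. Let $\cO_w$ consist of the germs all of whose monomials have weight at least $w$.

At the critical constant, $\cB_k$ has nonzero derivative in $b_{k\pm1}$, and $\cE_k$ has nonzero derivative in $a_{k\pm3}$. So \eqref{lattice} expresses every $a_{n+j}$ and $b_{n+j}$ as a rational function of these variables and $\tau$, regular at $0$. In this way $T$ acts on $\cO$ as an automorphism.

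Solve $\cB_{n+1}=\cB_{n+2}=\cB_{n+3}=0$ and then $\cE_{n+3}=0$. By Lemma \ref{crit} we obtain $\nabla^2b_n\in\cO_5$ and $\nabla^6a_n\in\cO_6$. Thus $T$ preserves each $\cO_w$. So does $T^{-1}$, because $\cO/\cO_w$ is finite-dimensional.

Call $\nabla^4a_n$ and $\nabla^5a_n$ the \emph{fast} variables. The operator $\nabla$ raises the weight of every other variable. A monomial containing a fast variable has weight at least $6$, and at least $8$ unless it is linear. The Leibniz rule therefore gives:
\begin{itemize}
\item[(i)] $\nabla\cO_w\subset\cO_{w+1}$ for $w\le5$;
\item[(ii)] $\nabla F\in\cO_7$ if $F\in\cO_6$ has no linear term in the fast variables.
\end{itemize}

\begin{lemma}\label{raise}
Let $\mathcal D=2\partial_c-\partial_\tau$. If a state variable has weight $w$, then its image under $\hbar\mathcal D$ lies in $\cO_{w+1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{flows}, $\hbar\mathcal Da=\nabla G$ and $\hbar\mathcal Db=\nabla J$, where $G=2G^c-G^\tau$ and $J=2J^c-J^\tau$. We have $G-G(0)\in\cO_2$ and $J\in\cO_3$. By (i), $\nabla^{j+1}G\in\cO_{j+3}$ for $j\le3$, and $\nabla^{j+1}J\in\cO_{j+4}$ for $j\le1$. This settles all but the fast variables.

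By \eqref{cancel}, the linear part of $\nabla^4G$ is a combination of shifts of $(M+3)\Delta^2\delta a$, up to terms in the parameters. By Lemma \ref{lin} and $\cE=0$, each such shift is a linear function of the parameters alone. So (ii) applies to $\nabla^4G$. Hence $\nabla^5G$ and $\nabla^6G$ lie in $\cO_7$.
\end{proof}

\subsection{Convergence of the state}

For $(\eta,\mu)$ near $(\eta_0,\mu_0)$, the solution $(u,V)$ is holomorphic near $\Gamma$, by analytic dependence on initial data. Fix a point with $c=1$ and adapted coordinates $(\eta,\mu,x_1)$, where $x_1$ is near $\Gamma$. Denote its parameters by $(\tau_1,h,\hbar)$. Keeping $n,h,\hbar$ fixed, move along
\[
c=1+2r,\qquad \tau=\tau_1-r,\qquad r=\tfrac18\eps^6(x-x_1),
\]
with $x$ near $\Gamma$. We have $\mathcal D(\frac14c^2-\frac23\tau^2)=\frac43+O(\eps^2)$. So after normalization to $c=1$, the moving point has adapted coordinates $(\eta,\mu,x)+O(\eps^2)$. The normalization itself changes $W$ by $O(\eps^4)$.

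Along this line $\frac d{dx}=\frac3{4\eps}\hbar\mathcal D$, and each parameter is $\eps^{\text{weight}}$ times a holomorphic function of $(x,\eps)$. By Lemma \ref{raise},
\begin{equation}\label{ode}
\frac{dW}{dx}=\mathcal V(W,x,\eps).
\end{equation}
For $W$ in any given bounded set, $\mathcal V$ is holomorphic for small $\eps$, including $\eps=0$. It is also holomorphic in $(\eta,\mu,x_1)$.

The vector $\widetilde W(x,\eps)$ is holomorphic near $\Gamma\times\{0\}$. Consider its defect $\partial_x\widetilde W-\mathcal V(\widetilde W,x,\eps)$. Near the starting point of $\Gamma$, Proposition \ref{propA} gives $W-\widetilde W=O(\eps^2)$. So the defect is $O(\eps^2)$ there, along a sequence $\eps\to0$. Its Taylor coefficients of order $0$ and $1$ in $\eps$ therefore vanish near the starting point, and by analyticity along all of $\Gamma$.

By Gronwall's inequality, the solution of \eqref{ode} exists along $\Gamma$ and satisfies $W=\widetilde W+O(\eps^2)$. The true state is meromorphic in $r$, so it coincides with this solution. Setting $x=x_1$, we have shown that $W=\widetilde W+O(\eps^2)$, uniformly in a neighborhood of $\{(\eta_0,\mu_0)\}\times\Gamma$.

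\subsection{Convergence of the partition function}

By \eqref{cancel}, modulo $\cO_4$,
\[
G^c_n+G^c_{n+1}\equiv-\tfrac14-\tfrac13\tau^2-\tfrac14(T+2+T^{-1})(a-\tfrac12)_n\equiv-\tfrac14-\tfrac13\tau^2-(a_n-\tfrac12).
\]
So \eqref{second} becomes $\hbar^2\partial_c^2\log\cT_n\equiv a_n-\frac12$.

Start again from the point $(\eta,\mu,x_1)$, but now vary only $c=1+\frac13\eps^6(x-x_1)$. The adapted coordinates are again $(\eta,\mu,x)+O(\eps^2)$, and $\hbar\partial_c=\frac12\eps\partial_x$. The convergence of the state gives
\[
\partial_x^2\log\cT_n=-u+O(\eps^2)\quad\text{along }\Gamma .
\]
At the starting point, $\log\cT_n$ and its first derivative agree with those of $\log\cT$ up to $O(\eps^2)$, by Proposition \ref{propA} and Cauchy's estimates. Integrating twice up to $x=x_1$ proves the proposition.\qed

\section{Proof of Theorem \ref{maps}: enumeration in all genera}\label{sec:maps}

Take $c,h$ as in \eqref{dictionary}. By Lemmas \ref{curve} and \ref{formal}, each $\cF_g''$ is holomorphic in $\CC\setminus[s_\crit,\infty)$. Indeed, $z(s)$ avoids $\pm1$ and the zeros of $\Sigma'$ there, and $z(s)/s\ne0$. By \eqref{formaltoda}, $\cF_g''$ has a convergent Puiseux expansion at $s_\crit$. We compute its leading singular term.

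\emph{Away from the critical point.} Let $(\tau,H)\ne(\frac14,0)$, so that $\Sigma''(z_\crit)<0$. The coefficients of \eqref{scalar} are holomorphic at $z_\crit$, since $z_\crit=1$ forces $h=0$. By \eqref{Xi},
\[
-4\Xi=\Sigma''-\frac{2z}{1-z^2}\Sigma' .
\]
At $z_\crit$ the last term contributes $0$ if $z_\crit<1$, and $\Sigma''(1)$ if $z_\crit=1$. Thus $-4\Xi(z_\crit)=\ell\,\Sigma''(z_\crit)$.

Substitute $\mathbf z=z_\crit(1-\rho^2y)$, $s=s_\crit(1-\rho^4x)$ and $\hbar=s_\crit\rho^5\lambda$ in \eqref{scalar}. We get
\[
y^2-\tfrac\ell3\lambda^2y''+O(\rho^2)=Kx,
\]
where the error is holomorphic in $\rho^2$ at each order in $\lambda$. By \eqref{PI}, the coefficient of $\lambda^{2g}$ in $y$ is $y_g\ell^gK^{(1-g)/2}x^{(1-5g)/2}+O(\rho^2)$. Now $\log\mathbf z=\log z_\crit-\rho^2y+O(\rho^4)$, and $T-2+T^{-1}=\hbar^2\partial_s^2(1+O(\rho^2))$. Take $x=1$ and put $\delta=1-s/s_\crit$. Up to a function holomorphic at $s_\crit$,
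\[
\cF_g''=-y_g\,\ell^gK^{(1-g)/2}\,s_\crit^{-2g}\,\delta^{(1-5g)/2}\,\big(1+O(\delta^{1/2})\big).
\]

\emph{At the critical point.} Here $s_\crit=s_c$ and $X=\frac54\delta$. Comparing \eqref{veq} with \eqref{string} gives $u_g=2^{(1-g)/3}v_g\,x^{(1-7g)/3}$ for $\eta=\mu=0$. By Lemma \ref{scalform}, again up to a holomorphic function,
\begin{align*}
\cF_g''&=-6^{2g}\,2^{(1-g)/3}\,v_g\,X^{(1-7g)/3}\big(1+O(X^{1/3})\big)\\
&=-v_g\,(5/2)^{(1-g)/3}\,s_c^{-2g}\,\delta^{(1-7g)/3}\big(1+O(\delta^{1/3})\big).
\end{align*}

\emph{Transfer.} By \cite[Chapter VI]{FS}, for functions holomorphic in the slit plane, a term $\delta^{-k}$ contributes $s_\crit^{-j}j^{k-1}(1+O(1/j))/\Gamma(k)$ to the coefficient of $s^j$. An error $O(\delta^{-k})$ contributes $O(s_\crit^{-j}j^{k-1})$. The asymptotics now follow from
\[
[s^{j-2g}]\cF_g''=(j+2-2g)(j+1-2g)\,[s^j]F_g,\qquad \mathcal Z_{j,g}=j!\,(s_\crit/r_\crit)^j\,[s^j]F_g .
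\]
For $g=0$ both Gamma factors are negative. For $g\ge1$ we have $y_g<0$ and $v_g<0$ by Appendix \ref{app:signs}. Hence $C_g>0$.\qed

\appendix

\section{The regularization factor}\label{app:reg}

The forms $\Sigma(w)\,dw/w$ and $\Sigma(w)^2\,dw/w$ have no residue at $w=1$. For the second this holds because $c^2w(1+w)^{-2}-\tau^2(w-w^3/3)$ has zero derivative at $1$. So each form has a primitive whose Laurent series at $1$ has no constant term. We denote this primitive by $\int_1^z$, and define finite parts by $\int_0^1=\int_0^z-\int_1^z$.

The numbers $I_1,I_2$ in \eqref{Freg} are the finite parts $\int_0^1\Sigma^j\,dw/w$ for $j=1,2$. For $I_2$, the six integrands
\[
\frac w{(1+w)^4},\quad \frac w{(1-w^2)^2},\quad \frac w{(1-w)^4},\quad \frac{w-w^3/3}{(1+w)^2},\quad \frac{w-w^3/3}{(1-w)^2},\quad w\Big(1-\frac{w^2}3\Big)^2
\]
have finite parts $\frac1{12},\ -\frac38,\ \frac16,\ \frac16,\ -\frac32,\ \frac{19}{54}$. Therefore \eqref{F01} splits as
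\begin{equation}\label{Fsing}
\cF_0=s^2F_{reg}+\frac12\int_1^{z(s)}(\Sigma(w)-s)^2\,\frac{dw}w .
\end{equation}

\section{The special solution of the string equation}\label{app:special}

We prove Proposition \ref{special} by the classical method of integral equations. Fix $G\ge0$ and write $(u,V)=\sum_{g\le G}(u_g,V_g)+(\tilde u,\tilde V)$. Put $\xi=\frac67x^{7/6}$. Let $Y$ be the vector with components $x^{-(2+j)/6}\tilde u^{(j)}$ for $j\le3$ and $x^{-(3+j)/6}\tilde V^{(j)}$ for $j\le1$. Then \eqref{string} becomes
\[
\frac{dY}{d\xi}=\Lambda Y+N(\xi,Y),\qquad N(\xi,0)=O(\xi^{-2G-2}),\qquad \partial_YN=O\big(|\xi|^{-2/7}+|Y|\big).
\]
The constant matrix $\Lambda$ is block diagonal. With $\kappa^2=3\cdot2^{1/3}$, one block has eigenvalues $\pm\kappa,\pm\sqrt2\kappa$ and the other has eigenvalues $\pm\kappa$. So we may assume that $\Lambda$ is diagonal, with real nonzero entries $\kappa_i$.

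Consider the domain $iR+\{|\arg\xi-\frac\pi2|<\pi-\delta\}$. From each of its points $\xi$, the two rays in the directions $\varphi=\frac\pi2\pm\frac\delta2$ stay in the domain, and $|\xi'|\ge c_0|\xi|$ on them. For each $i$ choose the direction with $\kappa_i\cos\varphi>0$. For large $R$ the equations
\[
Y_i(\xi)=-\int_\xi^{\infty e^{i\varphi}}e^{\kappa_i(\xi-\xi')}N_i(\xi',Y(\xi'))\,d\xi'
\]
define a contraction on a ball in the norm $\sup|\xi|^{2G+2}|Y|$. The fixed point is holomorphic in $\xi$, $\eta$ and $\mu$.

Any solution with $Y\to0$ satisfies the same equations for large $\im\xi$. This proves uniqueness, and shows that the solution does not depend on $G$ or $\delta$. The same argument, in the norm $\sup|\xi|^{-p}|Y|$, shows that a polynomially bounded solution of the linearized equation vanishes.

Finally, $u-u_0-u_1=O(x^{-13/3})$, and $\varpi_g''=-u_g$ for $g=0,1$ by Section \ref{sec:planar}. So we can define
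\[
\log\cT=\varpi_0+\varpi_1-\int_x^\infty(x'-x)(u-u_0-u_1)(x')\,dx' .
\]

\section{Signs of the genus coefficients}\label{app:signs}

Equation \eqref{PI} gives $y_1=-\frac1{24}$ and, for $g\ge2$,
\[
2y_g=\frac{25(g-1)^2-1}{12}\,y_{g-1}-\sum_{i=1}^{g-1}y_iy_{g-i}.
\]
Hence $y_g<0$ for all $g\ge1$.

The recursion for $v_g$ has terms of both signs. For $g\ge1$ put $w_g=-v_g$, $k_g=(7g-1)/3$, $\pi_g=k_g(k_g+1)$ and $B_g=\sum_{i=1}^{g-1}w_iw_{g-i}$. Equation \eqref{veq} gives
\[
w_1=\frac1{12},\qquad w_2=\frac{1925}{11664},\qquad w_3=\frac{509575}{419904}.
\]
For $g\ge3$ and $k=k_{g-1}$ it gives
\begin{gather*}
3w_g=\big(\tfrac32k^2+k-\tfrac13\big)w_{g-1}-\tfrac16\pi_{g-2}\big(k-\tfrac13\big)\big(k+\tfrac23\big)w_{g-2}+N_g,\\
N_g=3B_g-\sum_{i=1}^{g-2}w_iB_{g-i}-\sum_{i+j=g-1}\big(\tfrac32\pi_j+\tfrac34k_ik_j\big)w_iw_j .
\end{gather*}
We prove by induction that the ratios $r_j=w_{j+1}/w_j$ satisfy $\frac14\pi_j\le r_j\le\frac12\pi_j$. This holds for $j=1,2$. Let $g\ge4$, and assume it for $j\le g-2$.

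Let $2\le m\le g$ and $i\le m/2$. Since $\pi_{2l}\ge3\pi_l$,
\[
\frac{w_iw_{m-i}}{w_1w_{m-1}}=\prod_{l=1}^{i-1}\frac{r_l}{r_{l+m-i-1}}\le\Big(\frac23\Big)^{i-1}.
\]
Hence $B_m\le\frac12w_{m-1}$. So the first sum in $N_g$ is at most $\frac12B_{g-1}\le\frac14w_{g-2}\le\frac16w_{g-1}$. Using $k_ik_j\le\frac12(\pi_i+\pi_j)$, the second is at most
\[
\tfrac94\sum_{i+j=g-1}\pi_jw_iw_j\le9\,(B_g-w_1w_{g-1}).
\]
Therefore $-\frac52w_{g-1}\le N_g\le\frac32w_{g-1}$. Since also $\pi_{g-2}w_{g-2}\le4w_{g-1}$, we obtain
\[
\tfrac56k^2+\tfrac79k-3\ \le\ 3r_{g-1}\ \le\ \tfrac32k^2+k+\tfrac76 .
\]
For $k\ge k_3=\frac{20}3$, both bounds lie between $\frac34k(k+1)$ and $\frac32k(k+1)$. This completes the induction. In particular $v_g<0$ for all $g\ge1$.

\end{document}
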